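\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sph}{\mathbb{S}}

\begin{document}

\title[Shrinking Ricci Solitons on Spheres]
{Non-Einstein Shrinking Ricci Solitons on Spheres of All Large Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every sufficiently large $n$, the standard sphere $\Sph^n$ carries a gradient shrinking Ricci soliton which is not Einstein. The number of such solitons, up to homothety, tends to infinity with $n$. The metrics have cohomogeneity one. They arise by twisting asymptotically conical shrinkers of dimensions six to nine over a quaternionic projective space of large dimension. The proof does not use a computer.
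\end{abstract}

\maketitle

\section{Introduction}
A gradient Ricci soliton is a Riemannian manifold $(M^n,g)$ together with a function $f$, the potential, such that
\begin{equation}\label{1.1}
Ric+Hess(f)=\rho g
\end{equation}
with $\rho$ constant. It is shrinking if $\rho>0$, and we then normalize $\rho=1$. Shrinking solitons model finite-time singularities of the Ricci flow. On a compact manifold, every Ricci soliton which is not Einstein is a gradient shrinking soliton \cite{P}. We refer to \cite{Cao1} for a survey.

Many curvature conditions force a compact shrinker to be Einstein. Among them are local conformal flatness \cite{ELM}, harmonic Weyl curvature \cite{FG,MS} and Bach flatness \cite{CC}. Harmonic Weyl curvature is restrictive even locally. Li \cite{Li} classified the multiply warped gradient solitons with this property in dimensions $n\geq5$, and showed that they have at most two Ricci eigenvalues transverse to $\nabla f$. Kim \cite{Kim} then removed the warped product assumption.

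In the other direction, non-Einstein compact solitons were constructed by Koiso \cite{Ko}, Cao \cite{Cao2}, Wang--Zhu \cite{WZ} and others. All of these are K\"ahler. Dancer--Hall--Wang \cite{DHW} searched numerically for further examples of cohomogeneity one, and found none in the orbit types they considered. Very recently, Buttsworth--Wood \cite{BuW} constructed a compact soliton which is not Einstein, not K\"ahler and not a product, starting from a numerical approximation. This answered a question of Tian and Cao recorded in \cite{De}.

For spheres, the known results are rigidity theorems. Every soliton on $\Sph^2$ or $\Sph^3$ is round, by Hamilton \cite{Ha} and Ivey \cite{Iv}. The same is true on $\Sph^n$ if the curvature operator is positive \cite{BW} or the metric is strictly $1/4$-pinched \cite{BS}, and on $\Sph^4$ if the metric has cohomogeneity one \cite{S4}. Some spheres do carry non-round Einstein metrics, for example those of B\"ohm \cite{Bo}. This leaves the following problem.

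\medskip
\noindent\textbf{Main Question}.
\emph{Is every Ricci soliton on a sphere an Einstein metric?}
\medskip

As far as we know, no counterexample has been found in any dimension. We show that the answer is negative in all but finitely many dimensions.

\begin{theorem}\label{main}
For every positive integer $\nu$ there is an $n_0$ with the following property. For every $n\geq n_0$, the standard sphere $\Sph^n$ carries at least $\nu$ pairwise non-homothetic gradient shrinking Ricci solitons which are not Einstein.
\end{theorem}

To describe the metrics, write $n=4p+\ell+4$ with $\ell\in\{2,3,4,5\}$, and regard $\Sph^n$ as the unit sphere of $\mathbb H^{p+1}\oplus\mathbb R^{\ell+1}$. The group $Sp(p+1)Sp(1)\times O(\ell+1)$ acts with principal orbit $\Sph^{4p+3}\times\Sph^\ell$ and singular orbits $\Sph^{4p+3}$ and $\Sph^\ell$. Let $g_H+g_V$ be the splitting of the unit round metric of $\Sph^{4p+3}$ into its horizontal and vertical parts for the Hopf fibration over $\mathbb{HP}^p$. Theorem \ref{main} is a consequence of the following statement.

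\begin{theorem}\label{precise}
Fix $\ell\in\{2,3,4,5\}$ and $\nu\geq1$. For all sufficiently large $p$, there are $\nu$ pairwise non-homothetic smooth shrinking solitons on $\Sph^{4p+\ell+4}$ of the form
\begin{equation}\label{1.2}
g=ds^2+h_0^2(s)\,g_H+h_1^2(s)\,g_V+h_2^2(s)\,g_{\Sph^\ell},\qquad 0<s<T,
\end{equation}
each with a nonconstant potential $f=f(s)$.
\end{theorem}

The antipodal map belongs to the symmetry group, so we also obtain the following.

\begin{corollary}\label{rp}
Theorem \ref{main} remains true with $\mathbb{RP}^n$ in place of $\Sph^n$.
\end{corollary}

The proof treats $\ep=1/(4p)$ as a small parameter. Far from the orbit $\Sph^{4p+3}$, the soliton equation reduces as $\ep\to0$ to an explicitly solvable Ricci flow on the principal orbit. This is an instance of the relation between the Ricci flow and Einstein equations in large dimension observed by Perelman \cite[\S6]{P}. Near that orbit, the equation reduces to the shrinker equation on $\Sph^3\times\mathbb R^{\ell+1}$. Angenent--Knopf \cite{AK} constructed infinitely many asymptotically conical shrinkers on this manifold, using the oscillation about a Ricci flat cone found by B\"ohm \cite{Bo}. We need a version of their result that is stable under perturbation, so we include a proof based on the same mechanism.

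The matching of the two regions is degenerate. In the limit, the rate $b$ at which $\mathbb{HP}^p$ contracts is a free parameter. We use an exact Wronskian identity to replace the degenerate equation by a cubic equation for $b$. One root corresponds to a constant potential. The curvature of the Hopf fibration produces a second negative root, and this root gives our solitons. When $n$ is divisible by four, the two roots coincide on the cone, and we separate them by a first order expansion.

\begin{remark}
Our argument gives no explicit value of $n_0$. It does not decide the Main Question in low dimensions.
\end{remark}

The paper is arranged as follows. Section 2 sets up the ODE system and its basic identities. In Section 3 we solve the system near the two singular orbits, uniformly in the dimension. In Section 4 we follow the solutions issuing from $\Sph^\ell$ as the dimension tends to infinity. Section 5 treats the limit system, and Section 6 computes the second root. The theorems are proved in Section 7.

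\section{Preliminaries}
Throughout the paper $\ell\in\{2,3,4,5\}$ is fixed, and
\[
k=\ell+3\leq 8,\qquad N=4p,\qquad \ep=1/N,\qquad\theta=(1+8\ep)^{-2}.
\]
A prime denotes $d/ds$. The letter $C$ denotes positive constants which may change from line to line.

\subsection{The soliton equations.}
Let $L_i=h_i'/h_i$ and $(d_0,d_1,d_2)=(N,3,\ell)$. The Ricci eigenvalues of a principal orbit of \eqref{1.2} are (see \cite[Chapter 9]{Be})
\[
r_0=\frac{N+8}{h_0^2}-\frac{6h_1^2}{h_0^4},\qquad
r_1=\frac2{h_1^2}+\frac{Nh_1^2}{h_0^4},\qquad r_2=\frac{\ell-1}{h_2^2}.
\]
The mixed components of \eqref{1.1} vanish by symmetry. With $\xi=\sum d_iL_i-f'$, the remaining components are equivalent to (see \cite[\S1]{DHW})
\begin{equation}\label{2.1}
L_i'+\xi L_i=r_i-1,\qquad \xi'=-1-K,\qquad K:=\sum d_iL_i^2 .
\end{equation}
Define $x$ and $\phi$ by $x=h_0^2/(N+8)=e^{2\ep\phi}$. Then \eqref{2.1} becomes
\begin{equation}\label{sys}
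\begin{aligned}
\phi''+\xi\phi'&=\ep^{-1}(e^{-2\ep\phi}-1)-6\ep\theta h_1^2e^{-4\ep\phi},\\
L_1'+\xi L_1&=2h_1^{-2}-1+\ep\theta h_1^2e^{-4\ep\phi},\\
L_2'+\xi L_2&=(\ell-1)h_2^{-2}-1,\\
\xi'&=-1-\ep\phi'^2-3L_1^2-\ell L_2^2.
\end{aligned}
\end{equation}
This system depends smoothly on the real parameter $\ep\in[0,1]$. For $\ep=0$ we call it the \emph{limit system}. Its last three equations are then the shrinker equations for $ds^2+h_1^2g_{\Sph^3}+h_2^2g_{\Sph^\ell}$, and the first is $\phi''+\xi\phi'+2\phi=0$. We identify solutions which differ by a translation of $s$.

\subsection{Some basic identities.}
For a solution of \eqref{sys}, put
\begin{equation}\label{2.3}
\begin{aligned}
G&=3L_1+\ell L_2-\xi,\\
2F&=\xi^2-3L_1^2-\ell L_2^2-6h_1^{-2}-\ell(\ell-1)h_2^{-2}+k-1,\\
2f&=2F+\ep^{-1}(1-e^{-2\ep\phi})-\ep\phi'^2+3\ep\theta h_1^2e^{-4\ep\phi},\\
J&=\ep^{-2}(e^{-2\ep\phi}-1+2\ep\phi)-6\theta h_1^2e^{-4\ep\phi}.
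\end{aligned}
\end{equation}
These expressions are smooth at $\ep=0$, where $f=F+\phi$ and $J=2\phi^2-6h_1^2$. Let $m$ be a positive solution of $m'=\xi m$, and let $\Omega=f\phi'-f'\phi$.

\begin{lemma}\label{identities}
We have $f'=G+\phi'$, so $f$ is the potential. Moreover
\begin{equation}\label{wronskian}
f''+\xi f'+2f=0\qquad\text{and}\qquad (m\Omega)'=\ep fJm .
\end{equation}
If $\ep=0$, then $F'=G$ and $F''+\xi F'+2F=0$.
\end{lemma}

\begin{proof}
Let $\ep>0$ and $S=\sum d_ir_i$. Then $S'=-2\sum d_ir_iL_i$, and \eqref{2.3} reads
\begin{equation}\label{2.5}
2f=\xi^2-K-1-\sum d_i(r_i-1).
\end{equation}
Differentiating and using \eqref{2.1}, we get $f'=\sum d_iL_i-\xi=G+\phi'$. Differentiating again gives $f''+\xi f'=-2f$. Since $\phi''+\xi\phi'+2\phi=\ep J$, the formula for $(m\Omega)'$ follows. Letting $\ep\to0$ gives the statements for $\ep=0$.
\end{proof}

\subsection{The cone.}
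Define $h>0$ and $\psi$ by
\begin{equation}\label{2.6}
h_1^2=\frac{2h^2}{k-1}\,e^{2\ell\psi/k},\qquad h_2^2=\frac{(\ell-1)h^2}{k-1}\,e^{-6\psi/k},
\end{equation}
so that $\xi=kh'/h-G$. Following \cite{Bo} and \cite[\S2]{DHW}, set
\[
E=\frac{3\ell}{k}h^2\psi'^2+(k-1)\left(3e^{-2\ell\psi/k}+\ell e^{6\psi/k}-k\right).
\]
By convexity, $\psi^2+h^2\psi'^2\leq CE$. For every $\ep$, the definition of $F$ can be rewritten as
\begin{equation}\label{constraint}
\Big(h'-\frac{hG}{k-1}\Big)^2=1+\frac{E+h^2(2F-k+1)}{k(k-1)}+\frac{h^2G^2}{k(k-1)^2}.
\end{equation}
For the limit system, $m$ is a constant multiple of $h^ke^{-F}$, and
\begin{equation}\label{psi}
\psi''+\xi\psi'+\frac{2(k-1)}{h^2}\,\omega(\psi)\psi=0,\qquad
E'=-\frac{6\ell}{k}h^2\psi'^2\Big(\xi-\frac{h'}h\Big).
\end{equation}
Here $\omega(\psi)=(e^{6\psi/k}-e^{-2\ell\psi/k})/(2\psi)$ is smooth and positive, with $\omega(0)=1$. The last three equations of the limit system have the solution
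\begin{equation}\label{cone}
h=s,\qquad \psi=0,\qquad G=h,\qquad F=F_0:=\frac{h^2}2-a_0,\qquad a_0:=\frac{k+1}2 .
\end{equation}
It is the Ricci flat cone over $\Sph^3\times\Sph^\ell$ with its Gaussian potential. We call it \emph{the cone}.

\section{The local structure near the singular orbits}
The singular initial value problems have to be solved uniformly in $\ep$. We use the following lemma, in which $D=2\tau\,d/d\tau$.

\begin{lemma}\label{series}
Let $\mathcal M$ be a matrix polynomial, and let $\mathcal N(\tau,U,V)$ be an entire map of the form $\tau\mathcal N_1$ plus terms of degree at least two. Let $U_1$ be a vector with $\mathcal M(2)U_1=\mathcal N_1$. Suppose that these data depend continuously on a parameter in a compact set, and that $\|\mathcal M(j)^{-1}\|\leq C/j$ for $j=4,6,8,\dots$, uniformly in the parameter. Then there is a $\tau_0>0$ such that
\[
\mathcal M(D)U=\mathcal N(\tau,U,DU)
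\]
has a unique holomorphic solution $U=U_1\tau+O(\tau^2)$ on $|\tau|<2\tau_0$. The solution and its derivatives depend continuously on the parameter.
\end{lemma}

\begin{proof}
Consider the Banach algebra of series $\sum_{i\geq1}c_i\tau^i$ with norm $\sum|c_i|(2\tau_0)^i$. For $V=DU$, the equation is
\[
V=2U_1\tau+D\mathcal M(D)^{-1}\big(\mathcal N(\tau,D^{-1}V,V)-\tau\mathcal N_1\big).
\]
The operator $D\mathcal M(D)^{-1}$ is uniformly bounded on series of order at least two. Hence, for small $\tau_0$, the right side is a contraction of a ball of radius $C\tau_0$. The Taylor coefficients are determined recursively and are continuous in the parameter. Together with the uniform bound, this proves the lemma.
\end{proof}

\subsection{The orbit $\Sph^{N+3}$.}
\begin{lemma}\label{core}
For $\ep\in[0,1]$, $a\in[1,6]$, $c\in[-3,0]$ and $\lambda\in(0,1]$, there is a solution of \eqref{sys} on $0<s\leq\lambda\sqrt{\tau_0}$, continuous in the parameters, with
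\[
h_1(0)=\lambda,\quad \phi(0)=-ca,\quad h_2'(0)=1,\quad G'(0)=\frac{2a}{\ell+1}.
\]
The functions $\phi,h_1,f$ are even and analytic in $s$, and $h_2$ is odd and analytic. We have $h_1\leq C\lambda$ on this interval, and $h\leq C\lambda$, $E\leq C$ at its right endpoint. If $\ep=0$, then $F(0)=-a$ and $\phi=cF$.
\end{lemma}

\begin{proof}
Put $\tau=(s/\lambda)^2$, $\phi=-ca+u_0$, $h_1=\lambda e^{u_1}$, $h_2=se^{u_2}$ and $\xi=(\ell+\chi)/s$. Let $R_0,R_1$ be the right sides of the first two equations of \eqref{sys}. The system becomes
\begin{align*}
D^2u_i+(\ell-1+\chi)Du_i&=\tau\lambda^2R_i\qquad(i=0,1),\\
D^2u_2+(\ell-1+\chi)(1+Du_2)&=(\ell-1)e^{-2u_2}-\lambda^2\tau,\\
(D-1)\chi+2\ell Du_2&=-\lambda^2\tau-\ep(Du_0)^2-3(Du_1)^2-\ell(Du_2)^2 .
\end{align*}
It extends continuously to $\lambda=0$. The matrix $\mathcal M(j)$ has two diagonal entries $j(j+\ell-1)$, and a $2\times2$ block with entries $O(j^2)$ and determinant $(j-2)(j+1)(j+\ell-1)$. Thus it satisfies the bound in Lemma \ref{series}.

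Let $\alpha_i$ and $\chi_1$ be the coefficients of $\tau$ in $u_i$ and $\chi$. The equations at order $\tau$ determine $\alpha_0,\alpha_1$ and give $\chi_1=-\lambda^2-4\ell\alpha_2$, with $\alpha_2$ free. Since $\lambda^2G'(0)=6\alpha_1+6\ell\alpha_2+\lambda^2$, we can choose $\alpha_2$, continuously for $\lambda\in[0,1]$, to give the required $G'(0)$. Lemma \ref{series} now yields the solution and the bounds.

For $\ep=0$, Lemma \ref{identities} gives $(\ell+1)G'(0)=-2F(0)$. Also $m(F\phi'-F'\phi)$ is constant and vanishes at $s=0$. Hence $\phi=cF$.
\end{proof}

We call these the \emph{inner solutions}. For $\ep=1/(4p)$ they define smooth solitons near the zero section of $\Sph^{N+3}\times\mathbb R^{\ell+1}$.

\subsection{The orbit $\Sph^\ell$.}
Take parameters $b<0$ and $\beta_1,\beta_2>0$. Let $z=T-s$ and $\tau=\ep z^2$, and write
\[
h_0=ze^{u_0},\quad h_1=ze^{u_1},\quad h_2=\Big(\frac{N\beta_2}{|b|}\Big)^{1/2}e^{u_2},\quad \xi=-\frac{N+3+N\chi}{z}.
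\]
Then \eqref{2.1} becomes
\begin{equation}\label{tip}
\begin{aligned}
\ep D^2u_0+(1+2\ep+\chi)(1+Du_0)&=(1+8\ep)e^{-2u_0}-6\ep e^{2u_1-4u_0}-\tau,\\
\ep D^2u_1+(1+2\ep+\chi)(1+Du_1)&=2\ep e^{-2u_1}+e^{2u_1-4u_0}-\tau,\\
\ep D^2u_2+(1+2\ep+\chi)Du_2&=\ep(\ell-1)|b|\beta_2^{-1}\tau e^{-2u_2}-\tau,\\
(D-1)\chi+2Du_0+6\ep Du_1&=-\tau-(Du_0)^2-3\ep(Du_1)^2-\ell\ep(Du_2)^2.
\end{aligned}
\end{equation}
Put $y_i=\ep h_i^2$ and $w=\ep\xi^2$. The functions
\[
x=\frac{\tau e^{2u_0}}{1+8\ep},\quad y_1=\tau e^{2u_1},\quad y_2=\frac{\beta_2}{|b|}e^{2u_2},\quad w=\frac{(1+3\ep+\chi)^2}{\tau}
\]
make sense also for $\ep=0$.

\begin{lemma}\label{tiplemma}
For $\ep\in[0,1]$ and $(b,\beta_1,\beta_2)$ in a compact set, Lemma \ref{series} gives a solution of \eqref{tip} in which the coefficients of $\tau$ in $u_0$ and $u_1$ are
\[
\alpha_0=-\frac1{6|b|},\qquad \alpha_1=\alpha_0-\frac{|b|}{2\beta_1}.
\]
For $\ep=1/(4p)$ it defines a smooth soliton near $\{0\}\times\Sph^\ell$ in $\mathbb H^{p+1}\times\Sph^\ell$. For $\ep=0$ it satisfies
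\begin{equation}\label{outer}
\frac1{y_1}=\frac1x+\frac{|b|}{\beta_1(1-x)},\qquad y_2=\frac{\beta_2}{|b|}(1-x),\qquad w=\frac{(1-x)^2}{x}+\frac{1-x}{|b|}.
\end{equation}
\end{lemma}

\begin{proof}
Use the unknowns $u_1-u_0$, $u_2$, $(u_0+3\ep u_1)/(1+3\ep)$ and $\chi$, and take the same combinations of the equations. Then $\mathcal M(j)$ is block diagonal, with blocks
\[
(j-2)(1+\ep(j+4)),\qquad j(1+\ep(j+2)),\qquad
\begin{pmatrix}\ep j^2+(1+2\ep)(j+2)&1\\ 2(1+3\ep)j&j-1\end{pmatrix}.
\]
The last block has determinant $(j-2)(j+1)(1+\ep(j+2))$, and its entries are at most $Cj(1+\ep j)$. So the bound of Lemma \ref{series} holds uniformly in $\ep$. At order $\tau$, the third equation of \eqref{tip} determines the coefficient of $u_2$. Each of the other three reduces to $\chi_1=-1-4\alpha_0-12\ep\alpha_1$. This proves existence.

In the $\mathbb H^{p+1}$ directions the metric is
\[
e^{2u_0}g_{\rm Eucl}+\frac{1-e^{2u_0}}{z^2}(z\,dz)^2+\frac{e^{2u_1}-e^{2u_0}}{z^2}\,z^4g_V .
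\]
It is smooth, because $z\,dz$ and $z^4g_V$ are polynomial tensors. The function $f'=\sum d_iL_i-\xi$ is odd and analytic in $z$, so $f$ is smooth as well.

Let a dot denote $\xi\,d/ds=\tau^{-1}(1+3\ep+\chi)D$. For $\ep=0$, the system \eqref{tip} reads
\begin{equation}\label{flow}
\dot x=2(1-x),\quad \dot y_1=\frac{2y_1^2}{x^2}-2y_1,\quad \dot y_2=-2y_2,\quad \dot w=-2w-\frac{2(1-x)^2}{x^2}.
\end{equation}
Hence $(1-x)(1/y_1-1/x)$, $y_2/(1-x)$ and $(w-(1-x)^2/x)/(1-x)$ are constant. Their limits at $\tau=0$ are $2(\alpha_0-\alpha_1)$, $\beta_2/|b|$ and $-6\alpha_0$. This gives \eqref{outer}.
\end{proof}

For $\ep>0$ we call these the \emph{outer solutions}. Along an inner solution $m$ vanishes like $s^\ell$, and along an outer solution it vanishes like $z^{N+3}$. In both cases $m\Omega\to0$ at the singular orbit.

\section{The structure of the outer solutions in large dimension}
In this section we show that the outer solutions converge, as $\ep\to0$, to asymptotically conical solutions of the limit system.

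In the region $\xi<0$ we take $\delta=\xi^{-2}$ as the independent variable. It increases away from the orbit $\Sph^\ell$, and $w\delta=\ep$. Put
\[
v=(v_0,v_1,v_2)=\Big(\frac{x-1}{w},\ \delta h_1^2,\ \delta h_2^2\Big),\qquad
P=(P_0,P_1,P_2)=\Big(\frac{\phi'}{\xi},\ \xi L_1,\ \xi L_2\Big).
\]
For $\ep=0$ we set $w=0$ and $v_0=2\delta\phi$. Then $x=1+wv_0$ and $K=wP_0^2+\delta(3P_1^2+\ell P_2^2)$. Let $q=P-\Pi$, where
\[
\Pi_0=-\frac{v_0}x-\frac{6\theta w\delta v_1}{x^2},\quad
\Pi_1=-1+\frac{2\delta}{v_1}+\frac{\theta wv_1}{x^2},\quad
\Pi_2=-1+\frac{(\ell-1)\delta}{v_2}.
\]
Thus $w\Pi_0=r_0-1$, and $\Pi_i=r_i-1$ for $i=1,2$. With a dot again denoting $\xi\,d/ds$, the system \eqref{sys} becomes
\begin{align*}
\dot\delta&=2(1+K)\delta,& \dot w&=-2(1+K)w,\\
\dot v_0&=2xP_0+2(1+K)v_0,& \dot P_0&=-q_0/\delta+(1+K)P_0,\\
\dot v_i&=2v_i(P_i+1+K),& \dot P_i&=-q_i/\delta-(1+K)P_i\qquad(i=1,2).
\end{align*}
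It therefore has the form
\begin{equation}\label{slowfast}
\delta\frac{dv}{d\delta}=\mathcal A(w,\delta,v,q),\qquad
\delta\frac{dq}{d\delta}=-\frac{q}{2(1+K)\delta}+\mathcal B(w,\delta,v,q).
\end{equation}
Here $\mathcal A$ and $\mathcal B$ are smooth where $w,\delta\geq0$ and $x,v_1,v_2>0$, and $\mathcal A(0,0,v,0)=0$.

\begin{proposition}\label{neck}
Let $\mathcal K\subset(-\infty,0)\times(0,\infty)^2$ be compact. There are $\delta_0,\ep_0,C>0$ such that the following hold for $v_\infty=(b,\beta_1,\beta_2)\in\mathcal K$.

\smallskip
{\rm (i)} The limit system has a unique solution on $0<\delta\leq\delta_0$ with $|v-v_\infty|+|q|=O(\delta)$, and this bound is uniform on $\mathcal K$. If $\Delta$ denotes the difference between two such solutions, then
\begin{equation}\label{lip}
|\Delta v-\Delta v_\infty|+|\Delta q|\leq C\delta\,|\Delta v_\infty|.
\end{equation}
The functions $h_1,h_2,\xi$ do not depend on $b$, and $\phi=bF$. We call this the outer solution for $\ep=0$.

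\smallskip
{\rm (ii)} For $0<\ep\leq\ep_0$, the outer solution extends to $\delta=\delta_0$. Normalize $m=1$ at that point. Then the data of the solution there, and the integral of $fJm\,ds$ over $\delta\leq\delta_0$, are continuous functions of $(\ep,v_\infty)\in[0,\ep_0]\times\mathcal K$.
\end{proposition}

\begin{proof}
\emph{Step 1: a uniform estimate.}
The equation
\begin{equation}\label{reduced}
\frac{dv}{dw}=-\frac{\mathcal A(w,0,v,0)}{w}
\end{equation}
is smooth up to $w=0$, and it is \eqref{flow} written in the present variables. Let $v^0(w)$ be its solution given by \eqref{outer}. Letting $x\to1$ in \eqref{outer}, we see that $v^0(0)=v_\infty$.

We start the outer solution at $\tau=\tau_0$, with $\tau_0$ small and fixed. By Lemma \ref{tiplemma}, at this point $\delta$ is comparable to $\ep$, and $v-v^0(w)=o(1)$ as $\ep\to0$, uniformly on $\mathcal K$. By \eqref{2.1} we have $q=-(L_0'/w,L_1',L_2')$, which is $O(\ep)$ at this point.

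As long as $(w,v)$ stays in a fixed small neighborhood of the graph of $v^0$, and $|q|,\delta\leq1$, both $K$ and $\mathcal B$ are bounded. So, for a large constant $C$, \eqref{slowfast} shows that $|q|$ is decreasing whenever $|q|\geq C\delta$. Hence $|q|\leq C\delta$. It follows that $v$ satisfies \eqref{reduced} up to an error $O(\delta/w)$. The integral of this error is $O(\delta)$, because $\delta\,|dw|/w=|d\delta|$. Gronwall's inequality gives
\begin{equation}\label{apriori}
|v-v^0(w)|\leq C\delta+o(1),\qquad |q|\leq C\delta .
\end{equation}
If $\delta_0$ and $\ep_0$ are small, the solution therefore exists and satisfies \eqref{apriori} up to $\delta=\delta_0$.

Now let $\ep\to0$ along a sequence for which the parameters converge in $\mathcal K$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally on $(0,\delta_0]$ to a solution with $w=0$ and $|v-v_\infty|+|q|\leq C\delta$.

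\smallskip
\emph{Step 2: uniqueness of the limit.}
Take two such limit solutions, and let $M(\delta)=\sup_{(0,\delta]}|\Delta v|$. Since $q/\delta$ is bounded,
\[
\delta\frac{d\Delta q}{d\delta}=-\frac{\Delta q}{2(1+K)\delta}+O(|\Delta v|+|\Delta q|).
\]
Thus, for small $\delta$, the function $|\Delta q|$ is decreasing at every point of $(0,\delta]$ where it exceeds $C\delta M(\delta)$. Since it tends to zero at $0$, we obtain $|\Delta q|\leq C\delta M$. From $\mathcal A(0,0,v,0)=0$ we get
\[
|\Delta\mathcal A|\leq C(\delta|\Delta v|+|\Delta q|)\leq C\delta M,
\]
and so $|\Delta v-\Delta v_\infty|\leq C\delta M$. After decreasing $\delta_0$, this proves \eqref{lip} and uniqueness. In particular, the convergence in Step 1 holds without passing to a subsequence.

For $w=0$, the equations for $(v_1,v_2,q_1,q_2)$ form a closed system, to which the same argument applies. Hence $h_1,h_2,\xi$ do not depend on $b$. Next, $\xi'=-1-K$ with $K$ bounded, so
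\begin{equation}\label{gauss}
m\leq Ce^{-1/(C\delta)},\qquad |ds|\leq|d\xi|.
\end{equation}
This holds for $\ep=0$, and also for $\ep>0$ in the range of \eqref{apriori}. For $\ep=0$ it shows that the constant $m(F\phi'-F'\phi)$ is zero. Since $2\delta F\to1$ and $2\delta\phi\to b$, we get $\phi=bF$.

\smallskip
\emph{Step 3: the integral.}
For $\ep>0$, by \eqref{wronskian}, the integral equals the value of $-\Omega/\ep$ at $\delta_0$. So it is continuous there.

In the range of \eqref{apriori}, $x$ is bounded above and away from zero. Using \eqref{2.5}, we find $|f|+|\phi|\leq C/\delta$ and $|J|\leq C/\delta^2$. By \eqref{gauss} and dominated convergence, the integral over this range converges as $\ep\to0$ to the integral for the limit solution. The remaining part, over $\tau\leq\tau_0$, equals the value of $-m\Omega/\ep$ at $\tau_0$. There $\Omega$ is bounded by a power of $1/\ep$, while $m\leq Ce^{-1/(C\ep)}$. So this part tends to zero.
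\end{proof}

\section{The structure of the limit system near the cone}
In this section and the next, $\ep=0$, and we consider only the last three equations of \eqref{sys}. We shall match inner and outer solutions on a hypersurface $h=h_*$. The number $h_*>0$ is small and depends only on $\ell$.

\subsection{The inner solutions.}
Let $\mathcal H(h,F,G,E)$ be the larger root $h'$ of \eqref{constraint}. Suppose that $h$ is small, $|F|\leq7$, $|G|\leq1$ and $E\geq0$. Then $\mathcal H\geq1/2$, the function $1/\mathcal H$ is Lipschitz in $(F,G)$ uniformly in $E$, and
\begin{equation}\label{5.1}
\big|\mathcal H(h,F,G,E)^{-1}-\mathcal H(h,F,G,0)^{-1}\big|\leq C\min(E,1).
\end{equation}
Along an inner solution we have $h'=\mathcal H$ for small $s$. By Lemma \ref{identities}, $(h^kG)'=h^k(G^2-2F)$. With $h$ as the independent variable, this gives
\begin{equation}\label{volterra}
F(h)=-a+\int_0^h\frac{G}{\mathcal H}\,dy,\qquad
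G(h)=h^{-k}\int_0^h\frac{y^k(G^2-2F)}{\mathcal H}\,dy .
\end{equation}
Consider \eqref{volterra} with $E$ replaced by zero. By the contraction principle, for small $h_*$ it has a unique solution $(F^a,G^a)$ on $[0,h_*]$. This solution depends smoothly on $a\in[1,6]$, and $\partial_aF^a\leq-1/2$. It describes a solution of the limit system with $\psi=0$, which is the cone when $a=a_0$. We write
\[
\Gamma(a)=(F^a,G^a)(h_*).
\]
We also introduce polar coordinates by $(\psi,h\psi')=\varrho\,(\cos\vartheta,-\sin\vartheta)$. Along an inner solution, $\psi\to+\infty$ as $s\to0$. So $\varrho>0$ everywhere, by \eqref{psi}. We normalize $\vartheta$ by requiring $|\vartheta|<\pi/2$ near $s=0$.

\begin{lemma}\label{left}
If $h_*$ is small, every inner solution reaches $h=h_*$, with $h'=\mathcal H\geq1/2$ and $h_1\leq C$ along the way. At $h=h_*$ we have
\[
(F,G)\to\Gamma(a),\qquad \varrho\to0,\qquad\vartheta\to+\infty
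\]
as $\lambda\to0$, uniformly in $a$.
\end{lemma}

\begin{proof}
By \eqref{volterra}, the bounds $|F+a|\leq Ch^2$ and $|G|\leq Ch$ persist for $h\leq h_*$. By \eqref{constraint},
\begin{equation}\label{gamma}
\gamma:=h\xi-h'=(k-1)\Big(1+\frac{E}{k(k-1)}+O(h^2)\Big)^{1/2}\geq1 .
\end{equation}
So $E$ is nonincreasing, by \eqref{psi}, and the solution exists up to $h=h_*$. By Lemma \ref{core}, $E\leq C$ for $s\geq\lambda\sqrt{\tau_0}$. Hence $h_1\leq C\max(\lambda,h)$.

In a variable $t$ with $dt=ds/h$, the first equation of \eqref{psi} is
\[
\psi_{tt}+\gamma\psi_t+2(k-1)\omega(\psi)\psi=0 .
\]
For $s\geq\lambda\sqrt{\tau_0}$, the functions $\gamma$, $\omega$ and $\mathcal H$ are bounded above and below by positive constants. Therefore, for a small fixed $\zeta>0$, the function $V=E+\zeta\psi\psi_t$ is comparable to $E$ and satisfies $V_t\leq-V/C$. Since $dt=dh/(h\mathcal H)$, we obtain $E\leq C(\lambda/h)^{1/C}$ in this range. Thus $\varrho\to0$. By \eqref{5.1} and \eqref{volterra},
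\[
\sup_{[0,h_*]}\big(|F-F^a|+|G-G^a|\big)\leq C\int_0^{h_*}\min(E,1)\,dh\longrightarrow0 .
\]
Finally,
\[
\vartheta_t=\sin^2\vartheta-\gamma\sin\vartheta\cos\vartheta+2(k-1)\omega\cos^2\vartheta .
\]
This is positive at $\vartheta=-\pi/2$, so $\vartheta>-\pi/2$ throughout. For $\gamma=k-1$ and $\omega=1$, the quadratic form is positive definite, because $k<9$. By \eqref{gamma}, it remains uniformly positive definite when $h_*$ and $E$ are small. The $t$-length of the final interval on which $E$ is small tends to infinity as $\lambda\to0$. Hence $\vartheta\to+\infty$.
\end{proof}

\subsection{The outer solutions.}
We now parametrize the outer solutions by $(\beta,\kappa)$, where
\[
\beta_1=\frac{2\beta^2}{k-1}e^{2\ell\kappa/k},\qquad \beta_2=\frac{(\ell-1)\beta^2}{k-1}e^{-6\kappa/k},\qquad \beta>0.
\]
The quantities $h'$ and $\psi$ are smooth functions of $(\delta,v,q)$, and they tend to $\beta$ and $\kappa$ as $\delta\to0$. By uniqueness, the outer solution with $(\beta,\kappa)=(1,0)$ is the cone. So, for $(\beta,\kappa)$ near $(1,0)$, the outer solution extends to $h=h_*$ with $h'>0$. Let $\Lambda(\beta,\kappa)$ be the value of $(F,G)$ there. We write $d\mu=h^ke^{-F}ds$.

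\begin{lemma}\label{right}
{\rm (i)} If $\kappa=0$, then $\psi\equiv0$. If $(\beta,\kappa)\to(1,0)$ with $\kappa\neq0$, then $\psi/\kappa$ is uniformly bounded on $h\geq h_*$. It converges locally in $C^1$ to a fixed solution $\psi_0$ of
\begin{equation}\label{linpsi}
\frac{d^2\psi_0}{dh^2}+\Big(\frac kh-h\Big)\frac{d\psi_0}{dh}+\frac{2(k-1)}{h^2}\psi_0=0,
\end{equation}
which satisfies $\psi_0\to1$ and $d\psi_0/dh\to0$ at infinity.

\smallskip
{\rm (ii)} The map $\Lambda$, and the integrals of $F^3d\mu$ and $Fh^2d\mu$ over $h\geq h_*$, are differentiable at $(1,0)$. Their derivatives with respect to $\kappa$ vanish there.

\smallskip
{\rm (iii)} The vectors $\partial_\beta\Lambda(1,0)$ and $\partial_a\Gamma(a_0)$ are linearly independent.
\end{lemma}

\begin{proof}
For large $s$ we have $\int_s^\infty m\leq m(s)/|\xi(s)|$, and $m\psi'\to0$. Since $h$ is comparable to $|\xi|$, equation \eqref{psi} gives
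\[
|\psi'(s)|\leq C|\xi|^{-3}\sup_{[s,\infty)}|\psi| .
\]
Integrating, we obtain $|\psi-\kappa|+|\xi\psi'|\leq C|\kappa|\xi^{-2}$ for large $|\xi|$, uniformly in the parameters. We may regard \eqref{psi} as a linear equation for $\psi$, whose coefficients converge to those of \eqref{linpsi}. The Wronskian of two solutions of \eqref{linpsi} is a multiple of $h^{-k}e^{h^2/2}$, so at most one solution has the stated behavior at infinity. This proves (i).

Next we linearize the limit system at the cone. Up to terms of order at least two in $(\psi,\psi')$, we have
\[
h''-Gh'+(k-1)\frac{h'^2-1}{h}+h=0,\qquad G'=1+\frac{kh''}{h}.
\]
So the variation of $\psi$ decouples from the other variations. Let $\eta$ and $\hat G$ be the variations of $h'$ and $G$ at fixed $h$. Then
\[
\hat G=\eta_h+\Big(\frac{2(k-1)}h-h\Big)\eta,\qquad \hat G_h+\eta=\frac kh\,\eta_h,
\]
and therefore
\begin{equation}\label{lineta}
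\eta_{hh}+\Big(\frac{k-2}{h}-h\Big)\eta_h-\frac{2(k-1)}{h^2}\eta=0 .
\end{equation}
By these formulas and \eqref{constraint}, the variation of $(F,G)$ at $h_*$ and the pair $(\eta,\eta_h)(h_*)$ determine each other linearly. The indicial roots of \eqref{lineta} at $0$ are $2$ and $1-k$. The solutions which are bounded near $0$ are thus the multiples of
\[
\eta_0=\sum_{i\geq1}c_ih^{2i},\qquad c_1=1,\quad c_i=\frac{c_{i-1}}{2i+k-1}.
\]
This function is unbounded at infinity. So the solutions which are bounded at infinity form a space of dimension at most one.

Let $(\beta,\kappa)\to(1,0)$ and $\sigma=|\beta-1|+|\kappa|$. By \eqref{lip}, the difference between the outer solution and the cone, divided by $\sigma$, subconverges to a solution of the linearized system. Again by \eqref{lip}, its component $\eta$ tends to $\lim(\beta-1)/\sigma$ at infinity. Taking $\kappa=0$, we obtain a solution $\eta_\infty$ of \eqref{lineta} with limit $1$. It follows that in general $\eta=\eta_\infty\lim(\beta-1)/\sigma$. This proves (ii) for $\Lambda$.

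For the integrals, use $\xi$ as the variable of integration at infinity. Each integrand is then $e^{-\xi^2/2}$, times a power of $|\xi|$, times a smooth function of $(\delta,v,q)$. So \eqref{lip} allows us to differentiate under the integral sign, and (ii) follows.

Finally, $\partial_\beta\Lambda(1,0)$ corresponds to $\eta_\infty$. The variation $\partial_a(F^a,G^a)$ is bounded near $0$ and is not zero, so $\partial_a\Gamma(a_0)$ corresponds to a nonzero multiple of $\eta_0$. This proves (iii).
\end{proof}

\subsection{The matching map.}
We use the superscripts $-$ and $+$ for the values at $h=h_*$ of the inner and outer solutions. Let $(\beta,\kappa)$ be near $(1,0)$, with $\kappa>0$. By Lemma \ref{right}(i), $\varrho^+$ is comparable to $\kappa$, and $\vartheta^+$ has a bounded continuous branch. For an integer $j$, define
\[
\Phi(a,\beta,\lambda,\kappa)=\big(F^--F^+,\ G^--G^+,\ \vartheta^--\vartheta^+-2\pi j,\ \varrho^+-\varrho^-\big).
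\]
Near the cone we have $h'=\mathcal H$ at $h=h_*$. Hence $\Phi=0$ implies that $h_1,h_2,L_1,L_2,\xi$ all match. The two solutions then form a complete asymptotically conical shrinker on $\Sph^3\times\mathbb R^{\ell+1}$, of the kind constructed in \cite{AK}.

\begin{proposition}\label{degree}
Every neighborhood of $(a_0,1,0,0)$ contains a closed box
\[
\mathcal U=\mathcal Q\times[\lambda_1,\lambda_2]\times[\kappa_1,\kappa_2],\qquad\lambda_1,\kappa_1>0,
\]
such that, for a suitable $j$, the map $\Phi$ has no zero on $\partial\mathcal U$ and has Brouwer degree $\pm1$.
\end{proposition}

\begin{proof}
Let $\Psi(a,\beta)=\Gamma(a)-\Lambda(\beta,0)$. By Lemma \ref{right}(iii), $\Psi$ has degree $\pm1$ on every small square $\mathcal Q$ centered at $(a_0,1)$. Fix such a square, and let $\iota=\min_{\partial\mathcal Q}|\Psi|>0$. We make the following choices in turn, each uniformly on $\mathcal Q$.

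First choose $\kappa_2$ so small that $|\Lambda(\beta,\kappa)-\Lambda(\beta,0)|<\iota/2$ for $0<\kappa\leq\kappa_2$. By Lemma \ref{left}, choose $\lambda_2$ so small that, for $\lambda\leq\lambda_2$,
\[
|(F^-,G^-)-\Gamma(a)|<\iota/2\qquad\text{and}\qquad\varrho^-<\varrho^+(\beta,\kappa_2).
\]
Choose $j$ so that the third component of $\Phi$ is negative for $\lambda=\lambda_2$ and all $\kappa\in(0,\kappa_2]$. By Lemma \ref{left}, choose $\lambda_1<\lambda_2$ so that this component is positive for $\lambda=\lambda_1$ and all such $\kappa$. Finally, choose $\kappa_1<\kappa_2$ so that $\varrho^+(\beta,\kappa_1)<\varrho^-$ for all $\lambda\in[\lambda_1,\lambda_2]$.

Let $\bar\lambda$ and $\bar\kappa$ be the midpoints of the two intervals. The linear homotopy from $\Phi$ to $(\Psi,\bar\lambda-\lambda,\kappa-\bar\kappa)$ has no zero on $\partial\mathcal U$. The latter map has degree $\pm1$.
\end{proof}

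\section{The balancing constant}
To each zero of $\Phi$ we attach the number
\begin{equation}\label{B}
B=\frac{3\int Fh_1^2\,d\mu}{\int F^3\,d\mu},
\end{equation}
where the integrals are taken over the whole matched solution. The rate $b$ will be close to $-\sqrt B$, and we need $B\neq1$ to obtain a nonconstant potential. On the cone, $B=6/(k-1)$, which equals $1$ when $\ell=4$. For this reason we need the next term.

\begin{lemma}\label{balance}
There is a constant $B_1\neq0$ with the following property. Along any sequence of matched solutions with $\kappa>0$ and $(a,\beta,\lambda,\kappa)\to(a_0,1,0,0)$, the integral $\int F^3d\mu$ has a positive limit, and
\[
B=\frac6{k-1}+B_1\kappa+o(\kappa).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: only $\psi$ varies to first order.}
By Lemma \ref{right}(i), $E\leq C\kappa^2$ at $h_*$. On $h\leq h_*$, \eqref{psi} and \eqref{gamma} give $E'\geq-2(\xi-h'/h)E$. Thus $h^{2k-2}e^{-2F}E$ is nondecreasing, and
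\begin{equation}\label{6.2}
\psi^2\leq CE\leq C\kappa^2h^{2-2k}\qquad(0<h\leq h_*).
\end{equation}
Let $\|u\|=\int_0^{h_*}|u|h^kdh$. Since $\frac65(k-1)<k+1$, we have
\[
\|\min(E,1)\|\leq\|E^{3/5}\|=O(\kappa^{6/5}).
\]
Choose $\bar a$, tending to $a_0$, with $F^{\bar a}(h_*)=F(h_*)$. Put
\[
\Theta=|F-F^{\bar a}|+|G-G^{\bar a}|+\min(E,1).
\]
By \eqref{5.1} and \eqref{volterra},
\[
|F-F^{\bar a}|(h)\leq C\int_h^{h_*}\Theta\,dy,\qquad h^k|G-G^{\bar a}|(h)\leq C\|\Theta\|,
\]
with $C$ independent of $h_*$. Hence $\|\Theta\|\leq Ch_*\|\Theta\|+O(\kappa^{6/5})$. As $h_*$ is small, $\|\Theta\|=o(\kappa)$. In particular, $\Lambda(\beta,\kappa)=\Gamma(\bar a)+o(\kappa)$. Parts (ii) and (iii) of Lemma \ref{right} now give
\[
|\bar a-a_0|+|\beta-1|=o(\kappa).
\]
It follows that $\|F-F_0\|+\|1/h'-1\|=o(\kappa)$. Let $d\mu_0=h^ke^{-F_0}dh$. Using Lemma \ref{right}(ii) on $h\geq h_*$, we conclude that
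\begin{equation}\label{6.3}
\int F^3d\mu=\int F_0^3\,d\mu_0+o(\kappa),\qquad \int Fh^2d\mu=\int F_0h^2d\mu_0+o(\kappa).
\end{equation}
With respect to the normalized measure $\mu_0$, the function $h^2/2$ has the Gamma distribution with mean $a_0$, variance $a_0$ and third central moment $2a_0$. So the two integrals on the right sides of \eqref{6.3} are equal and positive.

\smallskip
\emph{Step 2: the contribution of $\psi$.}
By \eqref{2.6},
\[
3h_1^2=\frac{6}{k-1}\Big(h^2+h^2\big(e^{2\ell\psi/k}-1\big)\Big).
\]
By Lemma \ref{right}(i) and \eqref{psi}, $\psi/\kappa\to\psi_0$ locally uniformly on $(0,\infty)$, and $\psi/\kappa$ is bounded on $h\geq h_*$. On $h\leq h_*$, the bound on $h_1$ and \eqref{6.2} give
\[
h^2|e^{2\ell\psi/k}-1|\leq C|\psi|\leq C\kappa h^{1-k}.
\]
Dominated convergence and \eqref{6.3} now give the stated expansion, with
\[
B_1=\frac{12\ell}{k(k-1)}\cdot\frac{\int F_0h^2\psi_0\,d\mu_0}{\int F_0^3\,d\mu_0}.
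\]

\smallskip
\emph{Step 3: $B_1\neq0$.}
Let $M_i=\int h^i\psi_0\,d\mu_0$. Near $0$, both $\psi_0$ and $h\,d\psi_0/dh$ are $O(h^{(1-k)/2})$. Multiplying \eqref{linpsi} by $h^i$ and integrating by parts, we get
\[
iM_i=\big(i(i+k-1)+2(k-1)\big)M_{i-2}\qquad(i\geq2).
\]
Since $\psi_0\to1$ at infinity, $M_i>0$ for large $i$. The recursion then gives $M_2>0$. Therefore
\[
2\int F_0h^2\psi_0\,d\mu_0=M_4-(k+1)M_2=\frac{k+3}2M_2>0 .\qedhere
\]
\end{proof}

\section{Existence of non-Einstein shrinking Ricci solitons on spheres}
We now combine Propositions \ref{neck} and \ref{degree} with Lemma \ref{balance}.

\medskip
\noindent{\bf Proof of Theorem \ref{precise}.}
\emph{Step 1: the parameters.}
Take a box $\mathcal U$ from Proposition \ref{degree}, close to $(a_0,1,0,0)$, and let $\mathcal Z\subset\mathcal U$ be the compact set of zeros of $\Phi$. We may assume that $G^\pm\geq h_*/2$ on $\mathcal U$. By Lemma \ref{balance}, we may also assume that on $\mathcal Z$ the integral $\int F^3d\mu$ is positive, $B$ is close to $6/(k-1)\in[\frac67,\frac32]$, and $B-1$ is nonzero and of constant sign. For $\ell=4$, the last property holds because $B_1\neq0$ and $\kappa>0$.

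Choose an interval $[b_1,b_2]\subset[-2,-\frac12]$ which does not contain $-1$, and whose interior contains $-\sqrt B$ for every point of $\mathcal Z$. Let
\[
\mathcal V=\mathcal U\times[-3,0]\times[b_1,b_2],
\]
with coordinates $(a,\beta,\lambda,\kappa,c,b)$.

For small $\ep\geq0$, a point of $\mathcal V$ determines an inner solution, with parameters $(a,c,\lambda)$, and an outer solution, with parameters $(b,\beta,\kappa)$. By Lemma \ref{core}, Proposition \ref{neck} and continuous dependence, both reach $h=h_*$. Their data there are continuous in $\ep$ and in the point of $\mathcal V$. So the formula for $\Phi$ defines a map $\Phi_\ep$ on $\mathcal V$, the angles being continued from $\ep=0$.

Normalize $m=1$ at $h=h_*$ on both solutions, and let $I_\ep$ be the sum of the integrals of $fJm\,ds$ over the two solutions. By Proposition \ref{neck}(ii), the map
\[
\Xi_\ep=\big(\Phi_\ep,\ (\phi')^--(\phi')^+,\ I_\ep\big):\mathcal V\longrightarrow\mathbb R^6
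\]
converges uniformly to $\Xi_0$ as $\ep\to0$.

\smallskip
\emph{Step 2: the degree.}
For $\ep=0$, we have $\phi=cF$ on the inner solution and $\phi=bF$ on the outer one. Over $\mathcal Z$, the fifth component of $\Xi_0$ is therefore $(c-b)G^+$. If also $c=b$, then $f=(1+b)F$ and $J=2b^2F^2-6h_1^2$. By \eqref{B},
\begin{equation}\label{cubic}
I_0=2(1+b)(b^2-B)\int F^3m\,ds .
\end{equation}
This has opposite signs at $b=b_1$ and $b=b_2$, and these signs do not depend on the point of $\mathcal Z$. Hence, for one choice of sign, the linear homotopy from $\Xi_0$ to
\[
\big(\Phi,\ c-b,\ \pm(2b-b_1-b_2)\big)
\]
has no zero on $\partial\mathcal V$. So $\Xi_0$ has degree $\pm1$, and $\Xi_\ep$ has a zero in $\mathcal V$ for every sufficiently small $\ep>0$.

\smallskip
\emph{Step 3: a zero of $\Xi_\ep$ is a smooth soliton.}
At a zero, $F,G,\psi,\psi'$ match at $h=h_*$. By \eqref{constraint}, so do $h_1,h_2,L_1,L_2,\xi$. The derivative $\phi'$ matches as well, and hence so does $f'=G+\phi'$. It remains to show that $\phi^-=\phi^+$.

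Since $m\Omega$ vanishes at both singular orbits, \eqref{wronskian} gives
\[
\Omega^--\Omega^+=\ep I_\ep=0 .
\]
By \eqref{2.3}, $f^--f^+=(1+O(\ep))(\phi^--\phi^+)$. Therefore
\[
0=(f^--f^+)\phi'-f'(\phi^--\phi^+)=-(G+O(\ep))(\phi^--\phi^+).
\]
As $G\geq h_*/2$, we get $\phi^-=\phi^+$ for small $\ep$.

The two pieces thus form a single solution of \eqref{sys} on an interval $(0,T)$. Take $\ep=1/(4p)$. By Lemmas \ref{core} and \ref{tiplemma}, this solution defines a smooth shrinking soliton on the union of $\Sph^{N+3}\times\mathbb B^{\ell+1}$ and $\mathbb B^{N+4}\times\Sph^\ell$, glued by the identity along their common boundary. This union is the standard sphere $\Sph^{N+\ell+4}$.

At $h=h_*$ we have $f'=(1+b)G+o(1)$ as $\ep\to0$. This is nonzero for small $\ep$, because $-1\notin[b_1,b_2]$. So $f$ is not constant.

\smallskip
\emph{Step 4: the number of solitons.}
By Proposition \ref{degree}, we can choose $\nu$ boxes as in Step 1 such that values of $\lambda$ from different boxes differ by a factor greater than $e^6$. For large $p$, each box gives a soliton. We claim that no two of these are homothetic.

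By the trace of \eqref{1.1}, each has average scalar curvature $n$. So a homothety between two of them is an isometry. It preserves the potential up to a constant, since a function with zero Hessian on a compact connected manifold is constant.

The potential is a nonconstant solution of the linear equation in \eqref{wronskian}, and it is analytic at both ends. Hence its critical set is a finite union of orbits. The orbit $s=0$ is the only one of dimension $N+3$, so its volume is an isometry invariant. This volume is
\[
\operatorname{Vol}(\Sph^{N+3})\,(N+8)^{N/2}\,e^{\phi(0)}\lambda^3,\qquad 0\leq\phi(0)=-ca\leq18 .
\]
By the choice of the boxes, these volumes are distinct. This proves the claim and the theorem.
\hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{main} and Corollary \ref{rp}.}
Every $n\geq10$ can be written as $4p+\ell+4$ with $p\geq1$ and $\ell\in\{2,3,4,5\}$. So Theorem \ref{precise} gives $\nu$ solitons on $\Sph^n$ for all large $n$. None of them is Einstein: otherwise $\Delta f$ would be constant, and then $f$ would be constant by compactness.

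The metrics and potentials are invariant under the antipodal map, so they descend to $\mathbb{RP}^n$. The quotients are pairwise non-homothetic, because their universal covers are.
\hfill$\Box$

\end{document}
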